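\documentclass[11pt,leqno]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}

\def\qed{\hfill $\bullet$}
\def\proof{\noindent {\em Proof:}\ }
\newcommand{\pres}[2]{\langle {#1}\ |\ {#2} \rangle}
\newcommand{\sgp}[1]{\langle {#1}\rangle}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\ra{\rightarrow}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}

\begin{document}

\title{The Golod--Shafarevich Inequality\\ for Finite Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a finite solvable group with a cyclic presentation, or with any balanced presentation, is generated by three elements. This follows from an extension of the Golod--Shafarevich inequality, with no change in its constants, from finite $p$-groups to all finite solvable groups. For arbitrary finite groups we obtain a similar bound on the number of generators of the augmentation ideal. We also observe that finite solvable groups with balanced presentations have unbounded derived length.
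\end{abstract}

\section{Cyclic Presentations and Groups of Deficiency Zero}\label{Section:Introduction}

This article determines how many generators a finite solvable group can require if it has a cyclic presentation, or any other presentation with as many relators as generators. The answer is three. It comes from a general inequality that relates the generators and relators of a finite solvable group.

A word $w$ in $x_0,\ldots,x_{n-1}$ determines a \textbf{cyclic presentation}, whose $n$ relators are obtained from $w$ by shifting subscripts modulo $n$. The group so defined is the \textbf{cyclically presented group} $G_n(w)$. A presentation with $n$ generators and $r$ relators has \textbf{Euler characteristic} $\chi = 1-n+r$, and it is \textbf{balanced} if $r=n$. Every presentation of a finite group has $r \geq n$, and a finite group with a balanced presentation is said to have \textbf{deficiency zero}. We write $d(G)$ for the least number of generators of a group $G$.

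The finite groups $G_n(w)$ have been classified for positive words of length three by Edjvet and Williams \cite{EW}, and for positive words of length four by Bogley and Parker \cite{BP}. In the length four case all but two of the finite groups are solvable. Such classifications treat one shape of relator at a time. Behind them lies the older problem of describing the finite groups of deficiency zero, which includes the following two questions. See \cite{HNO,JR,Wamsley} and \cite[Problem 8.12]{Kourovka}.

\begin{description}
\item[Generators:] Can a finite group of deficiency zero require more than three generators?
\item[Derived Length:] Do the finite solvable groups of deficiency zero have bounded derived length?
\end{description}

Three generators can be necessary. Mennicke's group $G_3(x_1^{-1}x_0x_1x_0^{-3})$ is a finite $2$-group with abelianization $\Z_2^3$ \cite{Mennicke}. In the other direction there is the theorem of Golod and Shafarevich \cite{GS}, as sharpened by Gasch\"utz and Vinberg \cite{Vinberg}: every presentation of a nontrivial finite $p$-group $G$ satisfies
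\begin{equation}\label{Equation:GS}
r-n > \frac{d^2}{4}-d
\end{equation}
where $d = d(G)$. See \cite{Ershov} for a survey.

For other groups this theorem controls only the abelianization. The same is true of the extensions to infinite groups by Wilson \cite{Wilson} and, recently, Hillman \cite{Hillman}. But the abelianization can say very little about $d(G)$. For example, if $p$ is an odd prime and $\Z_{p-1}$ acts faithfully on $\Z_p^3$ by scalars, then $\Z_p^3 \rtimes \Z_{p-1}$ has cyclic abelianization and requires four generators. Passing to the subgroup $\Z_p^3$ does not help, since this multiplies $\chi$ by $p-1$. We know of no earlier bound of any size on $d(G)$ for the finite solvable groups of deficiency zero.

Our first two results answer the question on generators for solvable groups.

\begin{maintheorem}[Three Generators]\label{Theorem:Three} Every finite solvable group of deficiency zero is generated by three elements. In particular, for all $n$ and $w$, if $G_n(w)$ is finite and solvable then $d(G_n(w)) \leq 3$.
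\end{maintheorem}

\begin{maintheorem}[Golod--Shafarevich Inequality]\label{Theorem:Solvable} Let $G$ be a nontrivial finite solvable group and let $d = d(G)$. Every presentation of $G$ with $n$ generators and $r$ relators satisfies (\ref{Equation:GS}). In particular $r > d^2/4$.
\end{maintheorem}

Both are consequences of a test that applies to any finitely presented group.

\begin{maintheorem}[Infiniteness]\label{Theorem:Infinite} Let $G$ have a presentation with $n$ generators and $r$ relators, where $r-n \leq d^2/4-d$ for an integer $d \geq 4$. If $G$ has a finite solvable quotient that requires at least $d$ generators, then $G$ has arbitrarily large finite solvable quotients and is not virtually solvable.
\end{maintheorem}

Thus a cyclically presented group is infinite as soon as one of its finite solvable quotients requires four generators. Also, every finite quotient of a solvable group with a balanced presentation is generated by three elements, whether or not the group is finite.

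For an arbitrary finite group $G$ our method bounds $d_I(G)$, the least number of module generators for the augmentation ideal of $\Z G$. This number equals $d(G)$ when $G$ is solvable; see Section \ref{Section:Cocycles}. Let $\mathrm{Rad}(G)$ denote the largest solvable normal subgroup of $G$.

\begin{maintheorem}[Arbitrary Finite Groups]\label{Theorem:General} Let $G$ be a finite group with a presentation of Euler characteristic $\chi = 1-n+r$, and let $d = d_I(G)$.
\begin{enumerate}
\item[(a)] We have $d < 5+2\sqrt{\chi}$.
\item[(b)] If $d \geq 16$, then (\ref{Equation:GS}) holds.
\item[(c)] If $r=n$, then either $d(G) \leq 6$ or $d(G) = d(G/\mathrm{Rad}(G))$.
\end{enumerate}
\end{maintheorem}

Only Theorem \ref{Theorem:General} depends on the classification of finite simple groups. We do not settle the question on generators for nonsolvable groups. Section \ref{Section:Conclusion} explains why that case calls for a different method.

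For the second question, examples of derived length seven have been found by computer \cite{HHKR}. In fact there is no bound.

\begin{maintheorem}[Derived Length]\label{Theorem:Length} There are finite solvable groups of arbitrarily large derived length that have presentations with two generators and two relators.
\end{maintheorem}

This is a short deduction from a presentation of Behr and Mennicke \cite{BM} and a device of Campbell and Robertson \cite{CR}. We include it because we have not seen the consequence recorded.

We now describe the proof of Theorem \ref{Theorem:Infinite}. By an argument of Gasch\"utz, the hypothesis provides a simple $G$-module $M$ with many cocycles. Let $m$ be the dimension of $M$, and let $Q$ and $K$ be the image and kernel of the action. Each relator of $G$ gives rise to $|Q|$ relators for $K$, and $|Q|$ is not bounded in terms of $m$. The main idea is to assign weights to the generators of $K$ by means of the tensor powers of $M$. The number of relations of weight $j$ is then controlled by the dimension of the image of the group algebra of $Q$ in $\End(M^{\otimes j})$. This is at most $\binom{m^2+j-1}{j}$, however large $Q$ may be. The closest precedent that we know is the work of Koch and Venkov \cite{KV}, who used an automorphism of order two to force the relators of a pro-$p$ group into higher degree. The case $|Q|=2$ below is essentially theirs.

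Sections \ref{Section:Cocycles} and \ref{Section:Weights} contain preliminaries, and Section \ref{Section:Criterion} proves the basic criterion for infiniteness. Sections \ref{Section:One}--\ref{Section:Arbitrary} apply it in the cases listed in Table \ref{Table:Cases}, where brackets refer to results in this article. Section \ref{Section:Length} treats derived length. The last section assembles the proofs of the main theorems and gives an application to class field towers.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|c||c|}\hline
Dimension & Image $Q$ & $G$ is infinite if\\ \hline\hline
$m=1$ & cyclic & $d \geq 4$ and $\chi \leq (d-2)^2/4$ [\ref{Theorem:One}]\\ \hline
$m \geq 2$ & solvable & $d \geq 4$ and $\chi \leq (d-2)^2/4$ [\ref{Theorem:SolvableImage}]\\ \hline
$m \geq 2$ & arbitrary & \begin{tabular}{c} $d \geq 7$ and $\chi \leq (d-5)^2/4$ [\ref{Theorem:ArbitraryImage}(a)]\\ $d \geq 16$ and $\chi \leq (d-2)^2/4$ [\ref{Theorem:ArbitraryImage}(b)] \end{tabular}\\ \hline
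\end{tabular}
\end{center}
\caption{Groups With a $d$-Critical Module (see Section \ref{Section:Cocycles})}\label{Table:Cases}
\end{table}

\section{Generators and Cocycles}\label{Section:Cocycles}

For a group $H$, a field $k$, and a left $kH$-module $S$, let $Z^1(H,S)$ be the space of \textbf{cocycles}, the maps $c:H \ra S$ with $c(uv) = c(u)+uc(v)$. This space is naturally isomorphic to $\Hom_H(I,S)$, where $I$ is the augmentation ideal of $kH$. If $H$ is finite, then by a theorem of Cossey, Gruenberg, and Kov\'acs \cite{CGK}, the number $d_I(H)$ is the least integer $d$ such that
$$
\dim Z^1(H,S) \leq d \cdot \dim S
$$
for all simple $H$-modules $S$ over finite fields. This is the only description of $d_I(H)$ that we use. It shows that $d_I(H) \leq d(H)$ and that $d_I$ does not increase on passage to quotients. The next lemma goes back to Gasch\"utz \cite{Gaschutz}.

\begin{Lemma}\label{Lemma:Gaschutz} If $H$ is finite, then $d(H) = d_I(H)$ or $d(H) = d(H/\mathrm{Rad}(H))$. In particular $d(H) = d_I(H)$ if $H$ is solvable.
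\end{Lemma}

\proof Let $X$ be a quotient of $H$ of least order with $d(X) = d(H)$. If $X$ has no abelian minimal normal subgroup, then $X$ is a quotient of $H/\mathrm{Rad}(H)$ and the second alternative holds.

Otherwise let $S$ be such a subgroup and put $e = d(H)-1$. By minimality there are $u_1,\ldots,u_e \in X$ that generate $X$ modulo $S$. For any $s_1,\ldots,s_e \in S$, the subgroup $C = \sgp{s_1u_1,\ldots,s_eu_e}$ is proper and $SC = X$. The intersection $S \cap C$ is normal in $X$, so it is trivial. The map $su \mapsto s$ ($s \in S$, $u \in C$) is then a nonzero cocycle $X \ra S$ that sends $u_i$ to $s_i^{-1}$. Hence $|Z^1(X,S)| > |S|^e$, and so $d_I(H) \geq d_I(X) \geq e+1 = d(H)$. \qed

\bigskip

Guralnick and Hoffman \cite{GH} proved that $\dim H^1(Q,S) \leq \frac{1}{2}\dim S$ for every faithful simple module $S$ of a finite group $Q$. Hence for such a module
\begin{equation}\label{Equation:GH}
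\dim Z^1(Q,S) \leq \tfrac{3}{2}\dim S.
\end{equation}
For solvable $Q \neq 1$ this is elementary. A minimal normal subgroup has order prime to the characteristic and fixes no nonzero vector, so that $H^1(Q,S) = 0$.

Let $G$ be a finitely generated group and let $M$ be an absolutely simple $G$-module of finite dimension $m$ over a finite field. Let $Q$ be the image of $G$ in $\mathrm{GL}(M)$. We call $M$ \textbf{$d$-critical} if
$$
\dim Z^1(G,M) \geq (d-1)m+1 \quad \mbox{and} \quad d_I(Q) \leq d-1.
$$

\begin{Lemma}\label{Lemma:Critical} If $G$ has a finite quotient $H$ with $d_I(H) \geq d \geq 4$, then $G$ has a $d$-critical module whose image $Q$ is a quotient of $H$.
\end{Lemma}

\proof Among the simple $H$-modules $M$ over finite fields that satisfy $\dim Z^1(H,M) > (d-1)\dim M$, choose one whose image $Q$ has least order. Viewed over its endomorphism field, $M$ is absolutely simple and satisfies the same inequality. Cocycles on $H$ inflate injectively to $G$, so the first condition holds. If $d_I(Q) \geq d$, then some simple $Q$-module $S$ has $\dim Z^1(Q,S) > (d-1)\dim S$. By minimality $S$ is faithful for $Q$, contrary to (\ref{Equation:GH}). \qed

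\section{Weights and Growth}\label{Section:Weights}

Let $V$ be a finite dimensional vector space over a field $k$ and let $T = \prod_{i \geq 0} V^{\otimes i}$ be the algebra of noncommuting power series on $V$. Fix a basis of $V$ and give each basis element $v$ a positive integer \textbf{weight} $|v|$. The weight of a monomial is the sum of the weights of its letters, and the weight $|\rho|$ of a nonzero series $\rho$ is the least weight of a monomial that occurs in it. Let $T_{>j}$ be the ideal consisting of zero and the series of weight greater than $j$.

We need the weighted Golod--Shafarevich inequality of Vinberg and Koch; see \cite[Theorem 2.1]{EJ}. We recall the short proof.

\begin{Lemma}\label{Lemma:GS} Let $R$ be a finite dimensional subspace of $T_{>0}$, let $J$ be the ideal that it generates, and put $\Lambda_j = T/(J+T_{>j})$. Let $R_j$ and $V_j$ be the images of $R$ and $V$ in $T/T_{>j}$. If $0<t<1$ and
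$$
(1-t)\sum_{j \geq 0} (1+\dim R_j-\dim V_j)\,t^j \leq 0,
$$
then the series $\sum_j (\dim \Lambda_j)t^j$ diverges.
\end{Lemma}

\proof Let $\rho$ run over a basis of $R$ adapted to the subspaces $R \cap T_{>j}$. The displayed expression then equals $1-\sum_v t^{|v|}+\sum_\rho t^{|\rho|}$. Since $T_{>0} = \bigoplus_v Tv$, for $j \geq 0$ we have
$$
T_{>0}/(JV+T_{>j}) \cong \bigoplus_v \Lambda_{j-|v|},
$$
where $\Lambda_i = 0$ for $i<0$. Now $J = JV+\sum_\rho T\rho$, and the image of $T\rho$ in this quotient has dimension at most $\dim \Lambda_{j-|\rho|}$. Therefore
$$
\dim \Lambda_j-\sum_v \dim \Lambda_{j-|v|}+\sum_\rho \dim \Lambda_{j-|\rho|} \geq 1.
$$
If $\sum_j (\dim \Lambda_j)t^j$ converged, its product with $1-\sum_v t^{|v|}+\sum_\rho t^{|\rho|}$ would be at least $1/(1-t)$, contrary to the hypothesis. \qed

\bigskip

Let $K$ be a finitely generated group and let $\Delta$ be the augmentation ideal of $\F_pK$. We say that $K$ has \textbf{exponential $p$-growth} if $\sum_j \dim(\F_pK/\Delta^{j+1})\,t^j$ diverges for some $t$ with $0<t<1$. The dimensions here are unchanged if $\F_p$ is replaced by an extension field.

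\begin{Lemma}\label{Lemma:Growth} If $K$ has exponential $p$-growth, then $K$ has characteristic subgroups of arbitrarily large $p$-power index, and $K$ is not virtually solvable.
\end{Lemma}

\proof The image of $K$ in $\F_pK/\Delta^{j}$ is a finite $p$-group that spans this algebra, and the kernel is characteristic. This proves the first claim.

If $K$ were virtually solvable, these $p$-groups would have bounded derived length. The graded algebra $\bigoplus_j \Delta^j/\Delta^{j+1}$ is generated in degree one. Let $\mathfrak{L}$ be the Lie subalgebra generated by its degree one part. In degree $j$ it is spanned by the classes of the elements $u-1$, where $u$ is a group commutator of weight $j$, and its bracket is induced by the group commutator. So $\mathfrak{L}$ would be solvable. By a theorem of Lichtman \cite{Lichtman}, the enveloping algebra of a finitely generated solvable Lie algebra has subexponential growth. The graded algebra is a quotient of this enveloping algebra, so we have a contradiction. \qed

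\section{The Tensor Power Criterion}\label{Section:Criterion}

The following notation is fixed through Section \ref{Section:Arbitrary}. Let
$$
G = \pres{x_1,\ldots,x_n}{w_1,\ldots,w_r}, \qquad \chi = 1-n+r.
$$
Let $k$ be a finite field of characteristic $p$ and let $M$ be an absolutely simple $kG$-module of finite dimension $m$. Let $Q$ and $K$ be the image and kernel of $G \ra \mathrm{GL}(M)$, and let $I$ be the augmentation ideal of $kQ$. Define quotient algebras of $kQ$ by
\begin{eqnarray*}
A_j &=& \mbox{the image of $kQ$ in}\ \End_k(M \oplus M^{\otimes 2} \oplus \cdots \oplus M^{\otimes j}),\\
B_j &=& \mbox{the image of $kQ$ in}\ \End_k(M^{\otimes 2} \oplus \cdots \oplus M^{\otimes j}),
\end{eqnarray*}
with $A_0 = B_1 = 0$. Note that $A_1 = \End_k(M)$.

Every function $Q \ra k$ is a polynomial in the matrix entries multiplied by the square of the determinant, and so is a polynomial with no terms of degree less than two. It follows that $A_j = B_j = kQ$ for large $j$. Every simple module of a finite dimensional algebra is a composition factor of any faithful finite dimensional module. So there is a least integer $s \geq 2$ such that $M$ is a composition factor of $M^{\otimes s}$.

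\begin{Theorem}[Tensor Power Criterion]\label{Theorem:Criterion} Let $P$ be a finitely generated projective $kQ$-module that maps onto $I$. Put
\begin{eqnarray*}
h &=& \dim Z^1(G,M)-\dim \Hom_Q(P,M),\\
\beta_j &=& (r-n)\dim B_j+\dim (B_j \otimes_{kQ} P),\\
f(t) &=& 1-mh(t-t^s)+(1-t)\sum_{j \geq 2}\beta_jt^j.
\end{eqnarray*}
If $f(t) \leq 0$ for some $t$ with $0<t<1$, then $K$ has exponential $p$-growth.
\end{Theorem}

\proof We construct the data for Lemma \ref{Lemma:GS} in three steps and then count dimensions.

\paragraph{Generators.} Let $F$ be the free group on $x_1,\ldots,x_n$. Write $\bar{u}$ for the image in $Q$ of $u \in F$, and let $U$ be the kernel of $F \ra Q$. Let $W$ be the free $kQ$-module with basis $e_1,\ldots,e_n$, and let $\partial:F \ra W$ be the cocycle with $\partial x_i = e_i$. The map $e_i \mapsto \bar{x}_i-1$ is the boundary map of the Cayley graph of $Q$, whose fundamental group is $U$. It therefore maps $W$ onto $I$, and its kernel is spanned by $\partial(U)$.

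Lift $P \ra I$ to a homomorphism $P \ra W$. Let $V$ be the cokernel of the lift, and let $c:F \ra V$ be the cocycle induced by $\partial$. Since $P$ maps onto $I$, the set $c(U)$ spans $V$. For every quotient algebra $B$ of $kQ$, right exactness gives
\begin{equation}\label{Equation:V}
\dim (B \otimes_{kQ} V) \geq n\dim B-\dim (B \otimes_{kQ} P).
\end{equation}
Let $Y$ be the submodule of $V$ generated by $c(w_1),\ldots,c(w_r)$. Composition with $\partial$ identifies $Z^1(G,M)$ with the space of homomorphisms $W \ra M$ that annihilate every $\partial w_i$. Those that also annihilate the image of $P$ form $\Hom_Q(V/Y,M)$, which thus has dimension at least $h$. Hence
\begin{equation}\label{Equation:Y}
\dim (A_1 \otimes_{kQ} V/Y) = m \dim \Hom_Q(V/Y,M) \geq mh.
\end{equation}

\paragraph{Weights.} The group $Q$ acts diagonally on $T = \prod_i V^{\otimes i}$ by algebra automorphisms. Let $\mathfrak{a}_j$ be the kernel of $kQ \ra A_j$. The chain $V = \mathfrak{a}_0V \supseteq \mathfrak{a}_1V \supseteq \cdots$ reaches zero. Choose a basis of $V$ adapted to this chain, and give weight $j$ to the basis elements that lie in $\mathfrak{a}_{j-1}V$ but not in $\mathfrak{a}_jV$. Then
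$$
V_j = V/\mathfrak{a}_jV = A_j \otimes_{kQ} V.
$$
For $i,j \geq 1$ consider the $Q$-equivariant map
$$
V^{\otimes i} \longrightarrow \bigoplus V_{j_1} \otimes \cdots \otimes V_{j_i},
$$
where the sum is over all tuples of positive integers with $j_1+\cdots+j_i \leq j$. The kernel of each component is spanned by monomials, and a monomial survives in some component exactly when its weight is at most $j$. So the kernel of the map is $V^{\otimes i} \cap T_{>j}$. In particular, $T_{>j}$ is $Q$-invariant.

As a left module, $A_a$ embeds in a direct sum of copies of $M,\ldots,M^{\otimes a}$. So the $A_a$-module $V_a$ is a subquotient of such a sum. Each summand $V_{j_1} \otimes \cdots \otimes V_{j_i}$ is therefore a subquotient of a direct sum of modules $M^{\otimes b}$ with $i \leq b \leq j$, and when $i \geq 2$ it is a $B_j$-module. Separating the linear terms from the others, we obtain a decomposition of $kQ$-modules
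\begin{equation}\label{Equation:Split}
T_{>0}/T_{>j} = V_j \oplus N_j, \quad \mbox{where $N_j$ is a $B_j$-module.}
\end{equation}

\paragraph{Relations.} Define a homomorphism of Magnus type by
$$
\mu:F \ra (1+T_{>0}) \rtimes Q, \qquad \mu(x_i) = (1+c(x_i))\,\bar{x}_i.
$$
If $u \in U$, then $\mu(u)$ lies in $1+T_{>0}$, and the cocycle identity shows that its linear term is $c(u)$. Let $R$ be the $kQ$-submodule of $T_{>0}$ generated by the $r$ elements $\mu(w_i)-1$. Define $J$ and $\Lambda_j$ as in Lemma \ref{Lemma:GS}.

The ideal $J+T_{>j}$ is $Q$-invariant, so $\mu$ induces a homomorphism $G \ra \Lambda_j^\times \rtimes Q$. Its restriction to $K$ gives an algebra homomorphism $kK \ra \Lambda_j$ that annihilates the $(j+1)$st power of the augmentation ideal. This homomorphism is onto, because $c(U)$ spans $V$ and the image of $T_{>0}$ in $\Lambda_j$ is nilpotent. It thus suffices to show that $\sum_j (\dim \Lambda_j)t^j$ diverges.

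\paragraph{The count.} By (\ref{Equation:Split}), $R_j$ is an $A_j$-module generated by $r$ elements. If $j \geq s$, then $A_j = B_j$, so $\dim R_j \leq r \dim B_j$. With (\ref{Equation:V}) this gives
$$
\dim R_j-\dim V_j \leq \beta_j \qquad (j \geq s).
$$
Suppose that $1 \leq j<s$. Then $M$ is not a $B_j$-module, so the maximal ideal $\mathfrak{a}_1$ does not contain the kernel of $kQ \ra B_j$. Hence $A_j = A_1 \times B_j$, and each $A_j$-module is the sum of an $A_1$-component and a $B_j$-component. As before, the $B_j$-components contribute at most $\beta_j$ to $\dim R_j-\dim V_j$, where $\beta_1 = 0$. The $A_1$-component of $N_j$ is zero, so the $A_1$-component of $R_j$ depends only on linear terms. It is the image of $Y$ in $A_1 \otimes_{kQ} V$, which has codimension at least $mh$ by (\ref{Equation:Y}). Thus
$$
\dim R_j-\dim V_j \leq \beta_j-mh \qquad (1 \leq j<s).
$$
Since $R_0 = V_0 = 0$, the expression displayed in Lemma \ref{Lemma:GS} is at most $f(t)$, and that lemma completes the proof. \qed

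\bigskip

To apply the criterion we must bound the algebras $B_j$. Let $D_j$ be the image of $kQ$ in $\End_k(M^{\otimes j}) = \End_k(M)^{\otimes j}$. It is spanned by the symmetric tensors $u^{\otimes j}$ with $u \in Q$. For $j \geq 2$, the kernel $C_j$ of $B_j \ra B_{j-1}$ embeds in $D_j$. Setting $b_j = \dim C_j$, we have
\begin{equation}\label{Equation:Symmetric}
b_j \leq \dim D_j \leq \sigma_j, \quad \mbox{where}\quad \sigma_j = \binom{m^2+j-1}{j}.
\end{equation}
Note that $(1-t)\sum_j (\dim B_j)t^j = \sum_j b_jt^j$. We will write $\tau = m^2t$ and
\begin{equation}\label{Equation:E}
E = \sum_{j \geq 0}\sigma_jt^j = (1-t)^{-m^2} = \sum_{j \geq 0} \frac{\tau^j}{j!}\prod_{i=0}^{j-1}\left(1+\frac{i}{m^2}\right).
\end{equation}

\section{Dimension One}\label{Section:One}

The one-dimensional case is the one that determines the constants in (\ref{Equation:GS}).

\begin{Theorem}\label{Theorem:One} If $M$ is $d$-critical with $m=1$, where $d \geq 4$ and $\chi \leq (d-2)^2/4$, then $K$ has exponential $p$-growth.
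\end{Theorem}

\proof The group $Q$ is cyclic of order $q$ prime to $p$, so we may take $P = I$. We have $s = q+1$. If $q = 1$, then $P=0$, $h \geq d$, and $\beta_j = r-n$ for $j \geq 2$, so that
$$
f(t) \leq 1-d(t-t^2)+(r-n)t^2.
$$
If $q \geq 2$, then $h \geq d-1$. The modules $M^{\otimes 2},\ldots,M^{\otimes (q+1)}$ run once through the characters of $Q$. Each occurs once in $I$, except for the trivial character $M^{\otimes q}$. Thus
$$
f(t) \leq 1-(d-1)(t-t^{q+1})+\chi(t^2+\cdots+t^{q+1})-t^q.
$$
In both cases the right side equals
$$
\frac{1-t^q}{1-t}\left(1-dt+(d+r-n)t^2\right).
$$
The hypothesis on $\chi$ says that $d+r-n \leq d^2/4$. Hence $f(2/d) \leq 0$ and Theorem \ref{Theorem:Criterion} applies. \qed

\section{Solvable Image}\label{Section:SolvableImage}

In this section $M$ is $d$-critical with $d \geq 4$ and $m \geq 2$, and $Q$ is solvable. Put $\kappa = d-2$. The order of $Q$ may now be divisible by $p$, so $I$ need not be projective, and we must estimate the cost of replacing it by a projective module.

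Let $L$ be the largest normal subgroup of $Q$ of order prime to $p$. Since $M$ is faithful and simple, $Q$ has no nontrivial normal $p$-subgroup. So $L$ contains the Fitting subgroup of $Q$, and therefore $L$ contains its own centralizer in $Q$. In particular $L \neq 1$, so $L$ fixes no nonzero vector of $M$. Let
$$
\varepsilon = \frac{1}{|L|}\sum_{u \in L}u \qquad \mbox{and} \qquad g = d(Q/L).
$$
Then $\varepsilon$ is a central idempotent of $kQ$ and $\varepsilon M = 0$. Lemma \ref{Lemma:Gaschutz} gives $g \leq d_I(Q) \leq \kappa+1$.

We have $I = (1-\varepsilon)kQ \oplus \varepsilon I$, and $\varepsilon I$ is the augmentation ideal of $\varepsilon kQ \cong k[Q/L]$, which has $g$ generators. So we may take
$$
P = (1-\varepsilon)kQ \oplus (\varepsilon kQ)^g.
$$
Then $\dim \Hom_Q(P,M) = m$ and so $h \geq \kappa m+1$. Also $\beta_j = \chi\dim B_j+(g-1)\dim \varepsilon B_j$. Setting $\bar{b}_j = \dim \varepsilon C_j$, we obtain
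\begin{equation}\label{Equation:fSolvable}
f(t) \leq 1-m(\kappa m+1)(t-t^s)+\sum_{j \geq 2}\left(\chi b_j+(g-1)\bar{b}_j\right)t^j.
\end{equation}

\begin{Lemma}\label{Lemma:Loss} For $j \geq 2$ we have $(g-1)\bar{b}_j \leq \frac{\kappa}{16}m^2\sigma_{j-1}$.
\end{Lemma}

\proof We may extend scalars to the algebraic closure of $k$. By Clifford's theorem, the restriction of $M$ to $L$ has $x$ distinct simple constituents, all of the same dimension $y$ and the same multiplicity $z$. Put $\nu = xy^2$. Since $m = xyz$, we have $z = (m/\nu)y$. So each simple $(L \times L)$-module $X$ occurs in $\End(M) = M \otimes M^\ast$ with multiplicity at most $(m/\nu)^2\dim X$. Modules for $L \times L$ are semisimple, so for any finite dimensional one $D$ we have
$$
\dim (\End(M) \otimes D)^{L \times L} = \dim \Hom_{L \times L}(D^\ast,\End(M)) \leq (m/\nu)^2\dim D.
$$
Now $D_j \subseteq \End(M) \otimes D_{j-1}$, and the elements of $\varepsilon D_j$ are fixed by both left and right multiplication by $L$. Hence
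$$
\bar{b}_j \leq \dim \varepsilon D_j \leq (m/\nu)^2\sigma_{j-1}.
$$

If $g \leq 1$ there is nothing to prove, so it remains to show that $(g-1)/\nu^2 \leq \kappa/16$ when $g \geq 2$. This is clear if $\nu \geq 4$. If $\nu \leq 3$, then $y=1$ and $x = \nu$, so $L$ acts by scalars on each of the $x$ homogeneous components of $M$. The group $Q$ permutes these components. The kernel of this action contains $L$ and centralizes $L$, so it equals $L$. Thus $Q/L$ is a noncyclic subgroup of the symmetric group of degree $\nu$. This forces $\nu = 3$ and $g=2$, and indeed $1/9 \leq \kappa/16$ because $\kappa \geq 2$. \qed

\begin{Lemma}\label{Lemma:Two} If $m=2$ and $s=2$, then $g \leq 1$ and $b_j \leq 2(j+1)$ for all $j \geq 2$.
\end{Lemma}

\proof A scalar $\zeta \neq 1$ acts on $M^{\otimes 2}$ as $\zeta^2 \neq \zeta$. Since $s=2$, it follows that $Q$ contains no nonidentity scalar. A minimal normal subgroup of $Q$ is abelian of order prime to $p$, so over the algebraic closure it has exactly two eigenlines, and these are permuted by $Q$. In a suitable basis, every element of $Q$ is therefore diagonal or antidiagonal. The diagonal elements form a normal subgroup of order prime to $p$ and index at most two, so $g \leq 1$. Moreover $Q$ lies in the union of two planes in $\End(M)$, and the symmetric $j$-tensors on a plane form a space of dimension $j+1$. So $\dim D_j \leq 2(j+1)$. \qed

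\begin{Theorem}\label{Theorem:SolvableImage} If $M$ is $d$-critical with $m \geq 2$ and solvable image, where $d \geq 4$ and $\chi \leq (d-2)^2/4$, then $K$ has exponential $p$-growth.
\end{Theorem}

\proof We show that $f(t)<0$ for the value of $t$ given by $\tau = m^2t = 3/(2\kappa)$. Put
$$
\lambda = m(\kappa m+1)(t-t^s)-\tfrac{3}{2} = \left(\tfrac{3}{2}+mt\right)(1-t^{s-1})-\tfrac{3}{2}.
$$
Since $s \geq 2$ and $mt \leq 3/8$, we have
\begin{equation}\label{Equation:lambda}
\lambda \geq \left(m-\tfrac{3}{2}-mt\right)t>0.
\end{equation}
Now use $\chi \leq \kappa^2/4$, the bound (\ref{Equation:Symmetric}), and Lemma \ref{Lemma:Loss} in (\ref{Equation:fSolvable}). The result is
$$
f(t) \leq \Sigma(\kappa,m)-\tfrac{1}{2}-\lambda, \quad \mbox{where} \quad \Sigma(\kappa,m) = \frac{\kappa^2}{4}(E-1-\tau)+\frac{3}{32}(E-1).
$$
By (\ref{Equation:E}), $\Sigma(\kappa,m)$ is a power series in $1/\kappa$ and $1/m^2$ with nonnegative coefficients. So it does not increase when $\kappa$ or $m$ increases. In each row of Table \ref{Table:Numbers} we evaluate $E$ and $\Sigma$ at the least values of $\kappa$ and $m$ for that row.

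\begin{table}[ht]
\begin{center}
\begin{tabular}{|l||c|c|c|}\hline
Range & $E$ & $\Sigma$ & $\lambda$\\ \hline\hline
$\kappa \geq 3$, $m \geq 3$ & $(18/17)^9<1.673$ & $<0.453$ & $>0$\\ \hline
$\kappa = 2$, $m \geq 6$ & $(48/47)^{36}<2.134$ & $<0.491$ & $>0$\\ \hline
$\kappa = 2$, $3 \leq m \leq 5$ & $(12/11)^9<2.189$ & $<0.551$ & $>0.1$\\ \hline
$\kappa \geq 4$, $m = 2$ & $(32/29)^4<1.483$ & $<0.478$ & $>0$\\ \hline
$2 \leq \kappa \leq 3$, $m = 2$, $s \geq 3$ & $(16/13)^4<2.295$ & $<0.667$ & $>0.2$\\ \hline
\end{tabular}
\end{center}
\caption{Estimates for Solvable Image}\label{Table:Numbers}
\end{table}

In the third row, the lower bound (\ref{Equation:lambda}) takes the values $5/48$, $111/1024$, and $201/2000$ for $m = 3,4,5$. In the fifth row, $t$ is $3/16$ or $1/8$ and $\lambda \geq 2t-\frac{3}{2}t^2-2t^3$. Every row has $\Sigma<\frac{1}{2}+\lambda$, so $f(t)<0$.

In the cases not covered by the table we have $m=s=2$, and so $t = 3/(8\kappa) \leq 3/16$. By (\ref{Equation:fSolvable}), (\ref{Equation:lambda}), and Lemma \ref{Lemma:Two},
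$$
f(t)+\frac{1}{2} \leq \frac{\kappa^2}{4}\sum_{j \geq 2}2(j+1)t^j = \frac{\kappa^2t^2}{2}\cdot\frac{3-2t}{(1-t)^2} \leq \frac{9}{128}\cdot\frac{3}{(13/16)^2} = \frac{54}{169}.
$$
Again $f(t)<0$. Theorem \ref{Theorem:Criterion} completes the proof. \qed

\section{Arbitrary Image}\label{Section:Arbitrary}

When $Q$ is not solvable, Lemma \ref{Lemma:Loss} is unavailable and $H^1(Q,M)$ need not vanish. Cruder estimates still give the following.

\begin{Theorem}\label{Theorem:ArbitraryImage} Let $M$ be $d$-critical with $m \geq 2$. Then $K$ has exponential $p$-growth if either
\begin{enumerate}
\item[(a)] $d \geq 7$ and $\chi \leq (d-5)^2/4$, or
\item[(b)] $d \geq 16$ and $\chi \leq (d-2)^2/4$.
\end{enumerate}
\end{Theorem}

\proof Let $P$ be the projective cover of $I$. For each simple $kQ$-module $S$,
$$
\dim \Hom_Q(P,S) = \dim Z^1(Q,S) \leq (d-1)\dim S.
$$
So $P$ is a direct summand of $(kQ)^{d-1}$, and $\beta_j \leq (\chi+d-2)\dim B_j$. Put $\eta = d-\frac{5}{2}$. By (\ref{Equation:GH}) we have $h \geq \eta m+1$.

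Take $\tau = m^2t = \alpha/\eta$, where $\alpha>0$ will be chosen so that $\alpha+\tau/2 \leq 2$. Then
$$
mh(t-t^s) \geq (\alpha+mt)(1-t) = \alpha+(m-\alpha-mt)t \geq \alpha.
$$
If $\gamma$ is a positive number with $\chi+d-2 \leq \gamma\eta^2$, then (\ref{Equation:Symmetric}) gives
$$
f(t) \leq 1-\alpha+\gamma\alpha^2\cdot\frac{E-1-\tau}{\tau^2}.
$$
By (\ref{Equation:E}), the last fraction increases with $\tau$ and decreases with $m$.

In case (a) we have $\eta \geq 4.5$ and
$$
\chi+d-2 \leq \tfrac{1}{4}\eta^2-\tfrac{1}{4}\eta+\tfrac{33}{16} \leq 0.3\,\eta^2.
$$
Take $\alpha = 1.8$, so that $\tau \leq 0.4$. The fraction is at most $(0.9^{-4}-1.4)/0.16<0.78$, and $f(t)<-0.8+(0.3)(3.24)(0.78)<0$.

In case (b) we have $\eta \geq 13.5$ and
$$
\chi+d-2 \leq \tfrac{1}{4}\eta^2+\tfrac{5}{4}\eta+\tfrac{9}{16} \leq 0.35\,\eta^2.
$$
Take $\alpha = 1.9$, so that $\tau \leq 0.2$. The fraction is at most $(0.95^{-4}-1.2)/0.04<0.7$, and $f(t)<-0.9+(0.35)(3.61)(0.7)<0$. In both cases Theorem \ref{Theorem:Criterion} applies. \qed

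\section{Derived Length}\label{Section:Length}

Behr and Mennicke \cite{BM} (see also \cite{Sunday}) proved that for odd $N \geq 3$,
\begin{equation}\label{Equation:BM}
\mathrm{SL}(2,\Z_N)/\{\pm 1\} \cong \pres{x,b}{x^N,\ b^2,\ (xb)^3,\ (x^2bx^{(N+1)/2}b)^3}.
\end{equation}
Campbell and Robertson \cite{CR} obtained a balanced presentation for $\mathrm{SL}(2,p)$ by combining the first relator of a similar presentation with the last. We do the same here.

\begin{Lemma}\label{Lemma:Central} Let $N \geq 3$ be odd and let $j$ be an even positive integer with $2j \equiv 1$ mod $N$. Then
$$
\Gamma_N = \pres{x,y}{xyx = yxy,\ (y^2x^j)^3x^N = 1}
$$
is a finite central extension of $\mathrm{SL}(2,\Z_N)/\{\pm 1\}$.
\end{Lemma}

\proof By the first relation, conjugation by $b = xyx$ interchanges $x$ and $y$. So $b^2$ is central and $(x^2y^j)^3y^N = 1$. As $j$ is even, this puts $y^N$ in $\sgp{x,y^2}$. As $N$ is odd, it follows that $\Gamma_N = \sgp{x,y^2} = \sgp{x,y^2x^j}$. The element $x^N$ is a power of each of these last two generators, so it is central.

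The group $\pres{x,y}{xyx = yxy,\ b^2 = 1}$ is $\pres{x,b}{b^2,(xb)^3}$, with $y = bxb$. So the quotient of $\Gamma_N$ by the central subgroup $\sgp{b^2,x^N}$ has the presentation (\ref{Equation:BM}). The center of $\Gamma_N$ therefore has finite index, and the derived subgroup is finite by Schur's theorem. The abelianization is cyclic of order $6+3j+N$, so $\Gamma_N$ is finite. \qed

\section{Concluding Remarks}\label{Section:Conclusion}

We first assemble the proofs of the main theorems. Under the hypotheses of Theorem \ref{Theorem:Infinite} we have $\chi \leq (d-2)^2/4$, and Lemmas \ref{Lemma:Gaschutz} and \ref{Lemma:Critical} provide a $d$-critical module with solvable image $G/K$. By Theorems \ref{Theorem:One} and \ref{Theorem:SolvableImage}, $K$ has exponential $p$-growth. Both conclusions now follow from Lemma \ref{Lemma:Growth}.

Theorem \ref{Theorem:Solvable} follows from Theorem \ref{Theorem:Infinite} if $d \geq 4$. If $1 \leq d \leq 3$, then $d^2/4-d<0 \leq r-n$. The inequality $r>d^2/4$ holds because $n \geq d$. Theorem \ref{Theorem:Three} is the case $r=n$.

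In Theorem \ref{Theorem:General} we have $\chi \geq 1$. If (a) failed, we would have $d \geq 7$ and $\chi \leq (d-5)^2/4$. If (b) failed, we would have $d \geq 16$ and $\chi \leq (d-2)^2/4$. In either case $G$ would be infinite by Lemma \ref{Lemma:Critical} and Theorems \ref{Theorem:One} and \ref{Theorem:ArbitraryImage}. Part (c) follows from (a) and Lemma \ref{Lemma:Gaschutz}.

For Theorem \ref{Theorem:Length}, let $N$ run through the powers of three in Lemma \ref{Lemma:Central}. The group $\mathrm{SL}(2,\Z_N)$ has a normal $3$-subgroup with solvable quotient $\mathrm{SL}(2,3)$, so $\Gamma_N$ is solvable. The nonsolvable group $\mathrm{PSL}(2,\Z)$ embeds in the product of the groups $\mathrm{SL}(2,\Z_N)/\{\pm 1\}$, so the derived lengths are unbounded.

Next we note that Theorem \ref{Theorem:Solvable} needs only a cohomological hypothesis.

\begin{Corollary}\label{Corollary:Cohomology} Let $G$ be a finite solvable group and let $\chi$ be a positive integer. Suppose that for every prime $p$ and every simple $\F_pG$-module $S$,
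\begin{equation}\label{Equation:Partial}
\dim H^0(G,S)-\dim H^1(G,S)+\dim H^2(G,S) \leq \chi\dim S.
\end{equation}
Then $d(G)<2+2\sqrt{\chi}$.
\end{Corollary}

\proof By Lubotzky's formula \cite{Lubotzky}, $G$ has a profinite presentation on $n = d(G)$ generators in which the number of relators is
$$
r = \max_{p,S}\left(\left\lceil \frac{\dim H^2(G,S)-\dim H^1(G,S)}{\dim S}\right\rceil+n-\xi_S\right),
$$
where $\xi_S = 0$ if $S$ is trivial and $\xi_S = 1$ otherwise. Thus $1-n+r \leq \chi$. The proof of Theorem \ref{Theorem:Criterion} applies without change to a profinite presentation of a finite group. Indeed $k$ is finite, so $\partial$ and $\mu$ have profinite targets and extend continuously to the profinite completion of $F$. Sections \ref{Section:One} and \ref{Section:SolvableImage} use the presentation only through that theorem, so (\ref{Equation:GS}) holds whenever $G \neq 1$. \qed

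\bigskip

Golod and Shafarevich bounded the rank of the class group of a number field whose Hilbert class field tower is finite. For totally imaginary fields we can now bound the number of generators of the Galois group of the whole tower.

\begin{Corollary} If a totally imaginary number field of degree $2e$ has a finite Hilbert class field tower with Galois group $G$, then $d(G)<2+2\sqrt{e+1}$.
\end{Corollary}

\proof The group $G$ is solvable. Let $X$ be the spectrum of the ring of integers, and view a simple $\F_pG$-module $S$ as an \'etale sheaf on $X$. The top of the tower has no nontrivial unramified abelian extension. By the Hochschild--Serre sequence, $H^i(G,S) \ra H^i(X,S)$ is therefore bijective for $i \leq 1$ and injective for $i=2$. We have
$$
\sum_{i=0}^3(-1)^i\dim H^i(X,S) = e\dim S.
$$
This is the Euler characteristic formula with compact supports for $X[1/p]$ \cite[Theorem II.2.13]{Milne}, together with the fact that each closed point over $p$ has Euler characteristic zero. By Artin--Verdier duality \cite[Theorem II.3.1]{Milne}, $H^3(X,S)$ is dual to $\Hom_X(S,\mathbb{G}_m)$, which has dimension at most $\dim S$. So (\ref{Equation:Partial}) holds with $\chi = e+1$. \qed

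\bigskip

Two matters remain unresolved. We do not know whether (\ref{Equation:GS}) holds for all finite groups when $d = d_I(G)$ lies between $4$ and $15$. Nor do we know whether a nonsolvable finite group of deficiency zero can require four generators.

No argument based only on (\ref{Equation:Partial}) can bound $d(G)$ for all finite groups. To see this, let $G$ be a direct power of $\mathrm{SL}(2,5)$; compare \cite{GK}. Each factor is perfect, has trivial multiplier, and has a presentation with two generators and two relators. Over a splitting field, a simple $G$-module $S$ is a tensor product of simple modules for the factors, and we apply the K\"unneth formula. If at most one tensor factor is nontrivial, then the cohomology in degrees up to two is that of a single copy of $\mathrm{SL}(2,5)$. If exactly two are nontrivial, then $H^0 = H^1 = 0$ and $H^2$ is a tensor product of two first cohomology groups, of dimension at most $\dim S$. Otherwise all three groups vanish. So (\ref{Equation:Partial}) holds with $\chi = 1$, while $d(G)$ tends to infinity with the number of factors. These groups have balanced profinite presentations, and a bound on $d(G)$ for all finite groups of deficiency zero would have to show that almost none of them has a balanced presentation in the ordinary sense.

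\end{document}
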